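\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Definition}{Definition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Theorem}[Definition]{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ph}{\varphi}

\title{Subexponential Bounds for Violator Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A violator space is what remains of an LP-type problem when the objective
function is taken away. Clarkson's sampling algorithms still work in this
setting, but the subexponential analyses of Kalai and of Matou\v{s}ek, Sharir and
Welzl do not. We show that a subexponential bound holds nevertheless: in every
violator space with $n$ constraints and dimension $\delta$, a basis can be found
with an expected number of $O(\delta n)+2^{o(\delta)}$ violation tests. The space
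may be cyclic and degenerate.

For unique sink orientations of the $d$-cube, cycles allowed, the same approach
finds the sink in expected time $\exp(O(d^{2/3}\log^5 d))$.
\end{abstract}

\section{Introduction}

An objective function tells an algorithm whether it is making progress. As an
example, suppose that we want the smallest enclosing ball of $2\delta$ points in
$\mathbb{R}^{\delta-1}$. Some $\delta$ of the points determine this ball, and we
have a subroutine that handles any $\delta$ points. Trying all subsets takes
almost $4^\delta$ calls. It is much better to exchange points one at a time in
such a way that the radius grows. Once the radius exceeds the largest one
attainable without some point $h$, that point will never be dropped again. With
suitable random choices, many points are settled at once in this way, and the
expected number of calls becomes subexponential in $\delta$ \cite{Kal,MSW,G95}.

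What if there is no radius, and the subroutine only reports which constraints its
solution violates? This is the setting of \emph{violator spaces}, due to
G\"artner, Matou\v{s}ek, R\"ust and \v{S}kovro\v{n} \cite{GMRS}. Exchange steps
may now run in cycles, and the argument above is lost. Much of the theory of
random sampling survives, including Clarkson's algorithms \cite{C95,GMRS,BG} and
the bounds of Clarkson, G\"artner, Lengler and Szedl\'ak for sampling with removal
\cite{CGLS}. As the latter paper explains, the purpose of such abstractions is to
find out which assumptions each result requires. We settle this for the
existence of a subexponential bound: it does not require an objective function.

Our algorithms are randomized and always correct, and all bounds are in
expectation. For $n$ constraints and dimension $\delta$, we prove the following.
\begin{itemize}
\item In \emph{every} violator space, a basis can be found with
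\[
O(\delta n)+\exp\left(O\left(\delta\,
\frac{(\ln\ln\ln\delta)^3}{\ln\ln\delta}\right)\right)
=O(\delta n)+2^{o(\delta)}
\]
violation tests (Theorem~\ref{thm:main}). The bound of \cite{GMRS} is
$O(\delta n+\delta^{O(\delta)})$.
\item If $n=O(\delta)$, the total running time can be made $2^{o(\delta)}$ as well
(Theorem~\ref{thm:core}).
\item In every \emph{unique sink orientation} of the $d$-cube, the sink can be
found in time $\exp(O(d^{2/3}\log^5d))$ (Theorem~\ref{thm:uso}). The best
published bound is $O(1.438^d)$; see \cite{SzW,HZ}.
\end{itemize}
The first bound counts violation tests only: for large $n$, we do not obtain a
subexponential bound on the computation between the tests. All three results are
asymptotic, and we make no claim of practical efficiency.

Here is the idea. We remove constraints as long as the remaining subproblem is
one that we have not solved yet. When hardly more than $\delta$ constraints are
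left, we solve it by brute force and start over. Every such \emph{walk} ends in a
new subproblem, so it is enough to make sure that there are only $2^{o(n)}$
possible ends. A structural lemma lets the walk remove almost all members of a
random sample, drawn from pools of constraints that change along the way. All
walks use the same random choices, so the end of a walk depends essentially only
on how often each constraint has been in a pool. Finally, on some time scale these
frequencies can be predicted from a short initial part of each time interval.
This gives every end a short description.

Section~\ref{sec:basics} contains the definitions and the structural lemma. We
analyze walks in Section~\ref{sec:core} and reduce the number of constraints in
Section~\ref{sec:main}. Unique sink orientations are treated in
Section~\ref{sec:uso}.

\section{Definitions and Basics}\label{sec:basics}

\subsection{Spaces}

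We abbreviate $S\cup\{g\}$ to $S+g$, and $\binom{n}{\le k}$ is the number of
subsets of $[n]$ of size at most $k$.

\begin{Definition}[\cite{GMRS}]
A \emph{violator space} consists of a finite set $H$ of \emph{constraints} and a
map $V:2^H\to2^H$ with two properties.
\begin{itemize}
\item[(i)] \emph{Consistency:} $G\cap V(G)=\emptyset$ for all $G\subseteq H$.
\item[(ii)] \emph{Locality:} if $G\subseteq G'\subseteq H$ and
$G'\cap V(G)=\emptyset$, then $V(G')=V(G)$.
\end{itemize}
A \emph{basis} of $G$ is a minimal $B\subseteq G$ with $V(B)=V(G)$. The
\emph{dimension} is the largest size of a basis of any set.
\end{Definition}

An algorithm is given $H$ and an upper bound $\delta\le n=|H|$ on the dimension,
and has to find a basis of $H$. It accesses $V$ through the primitive of
\cite{GMRS}, the \emph{violation test}: given $G$ with $|G|\le\delta$ and
$h\notin G$, decide whether $h\in V(G)$.

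The axioms imply \emph{monotonicity}: if $B\subseteq G\subseteq G'$ and
$V(B)=V(G')$, then $G\cap V(B)=\emptyset$, and hence $V(G)=V(B)$. It therefore
suffices to find a set $G$ with $|G|\le\delta$ and $V(G)=\emptyset$. Deleting
elements $h\notin V(G\setminus\{h\})$ one at a time turns it into a basis of $H$.

LP-type problems are equivalent to the acyclic violator spaces \cite{GMRS}. The
same paper observes that the analysis of \cite{MSW} breaks down in the presence of
cycles. Brise and G\"artner \cite{BG} simplified Clarkson's algorithms for
violator spaces, and Har-Peled \cite{HP} gave an incremental algorithm with
$O(\delta^{\delta+1}n)$ violation tests. A polynomial bound is impossible, by the
recent lower bound for unique sink orientations of Balig\'acs, Disser and Mosis
\cite{BDM}, combined with the reduction in \cite{GMRS}.

\subsection{Removing constraints}

We name a subproblem by the constraints that it leaves out. Let
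\[
m=n-\delta,\qquad W(S)=V(H\setminus S)\quad\text{for }S\subseteq H.
\]
A constraint $g\notin S$ is \emph{free} at $S$ if $g\notin W(S+g)$. In the
terminology of \cite{CGLS}, this says that $g$ is not extreme in $H\setminus S$.
Let $F(S)$ be the set of constraints that are free at $S$.

\begin{Lemma}\label{lem:W}
Let $S\subseteq H$.
\begin{itemize}
\item[(i)] $W(S)\subseteq S$. If $W(C)\subseteq S\subseteq C$, then $W(S)=W(C)$.
In particular, $g\notin S$ is free at $S$ if and only if $W(S+g)=W(S)$.
\item[(ii)] If $S\subseteq S'\subseteq C$ and $W(C)=W(S)$, then $W(S')=W(S)$. In
particular, $C\setminus S\subseteq F(S)$.
\item[(iii)] There is $C\supseteq S$ with $|C|=\max(m,|S|)$ and $W(C)=W(S)$. In
particular, $|F(S)|\ge m-|S|$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (i) restates the axioms, and (ii) restates monotonicity. For (iii), extend a
basis of $H\setminus S$ to a subset of $H\setminus S$ of size
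$\min(\delta,n-|S|)$, and let $C$ be the complement of this subset.
\end{proof}

\begin{Definition}
To \emph{query} a set $C$ with $|C|\ge m$ means to compute $W(C)$, which takes at
most $n$ violation tests. A set $S$ is \emph{solved} if
$W(C)\subseteq S\subseteq C$ for some $C$ queried so far. Otherwise it is
\emph{open}.
\end{Definition}

We know $W(S)$ for every solved set $S$, and we are done once $\emptyset$ is
solved. Moreover,
\begin{equation}\label{eq:open}
S\text{ open},\ g\in F(S)\quad\Longrightarrow\quad S+g\text{ open}.
\end{equation}
Indeed, a query $C$ that solves $S+g$ has $W(C)=W(S+g)=W(S)\subseteq S$, so it
solves $S$ as well.

\subsection{Pools}

From now on $n$ is sufficiently large, and
\[
r=\lceil n^{1/5}\rceil,\qquad \ell=\lceil n^{2/3}\rceil.
\]
Suppose that no member of a set $X$ is free at $S$. Then $F(S)$ is a large set
that avoids $X$, but we may not be able to compute it if $S$ is open. The next
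lemma provides a substitute that is computed from subproblems in which at least
$r$ members of $X$ have been removed. It matters that the substitute is specified
by only a few members of $X$, much like a container is specified by its
fingerprint in the method of Kleitman and Winston \cite{KW}.

\begin{Definition}\label{def:pool}
A \emph{key} is a pair $(A,D)$ of disjoint subsets of $H\setminus S$, each of size
at most $\ell$. Its \emph{pool} at $S$ is $P=F(S\cup A)$ if $|A|\ge r$, and
\[
P=\Bigl\{g\notin S\cup A\cup D:\ E\cap W(S\cup A\cup E+g)\ne\emptyset
\text{ for all }E\in\tbinom{D}{r}\Bigr\}
\]
if $|A|<r$. We also allow a \emph{void} key, whose pool is empty.
\end{Definition}

\begin{Lemma}\label{lem:pool}
Let $X\subseteq H\setminus S$ and $X\cap F(S)=\emptyset$. Then there is a key with
$A,D\subseteq X$ whose pool $P$ at $S$ satisfies
\[
P\cap(S\cup X)=\emptyset,\qquad |P|\ge m-|S|-\ell.
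\]
\end{Lemma}

\begin{proof}
Call $A\subseteq X$ \emph{closed} if $F(S\cup A)\cap X=\emptyset$. The empty set
is closed. Let $A$ be a largest closed set of size at most $\ell$, and write
$S'=S\cup A$. If $|A|\ge r$, the key $(A,\emptyset)$ works by
Lemma~\ref{lem:W}(iii).

Now let $|A|<r$ and $x\in X\setminus A$. No closed set has its size in
$(|A|,\ell]$. Starting from $S'+x$, we can therefore add a currently free member
of $X$ at least $\ell-r$ times. This yields $E_x\subseteq X\setminus(A+x)$ with
\[
|E_x|\ge\ell-r,\qquad W(S'\cup E_x+x)=W(S'+x).
\]
Put each member of $X\setminus A$ into $D$ independently with probability
$n^{-2/5}$. Then $\E|D|\le n^{3/5}$ and $\E|D\cap E_x|\ge n^{4/15}/2$. By the
inequalities of Markov and Chernoff, some outcome has $|D|\le\ell$ and
$|D\cap E_x|\ge r$ for all $x$. Let $P$ be the pool of this key $(A,D)$.

For $x\in X\setminus(A\cup D)$, choose an $r$-set $E\subseteq D\cap E_x$. By
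Lemma~\ref{lem:W}(ii), $W(S'\cup E+x)=W(S'+x)\subseteq S'+x$. This set is disjoint
from $E$, so $x\notin P$. Hence $P$ avoids $S\cup X$.

For the size bound, we show $F(S')\subseteq P$. Let $g\in F(S')$. As $A$ is
closed, $g\notin X$. If $g\notin P$, there is an $r$-set $E\subseteq D$ with
$W(S'\cup E+g)\subseteq S'+g$. Lemma~\ref{lem:W}(i) gives
$W(S'\cup E+g)=W(S'+g)=W(S')$. Then $E\subseteq F(S')$ by Lemma~\ref{lem:W}(ii),
although $A$ is closed. This is a contradiction.
\end{proof}

\section{Upper bound for few constraints}\label{sec:core}

In this section, we find a basis in time $2^{o(n)}$. For an integer $K\ge2$, set
\[
w=K^{2K},\quad L=w^2,\quad q=w^4,\quad J=3q^6,\quad T=Lq^J,\quad N=T/K.
\]
We take the largest $K$ for which $T\le n^{1/10}$. Since
$\ln\ln T=\Theta(K\ln K)$, we have
\begin{equation}\label{eq:K}
K=\Theta\left(\frac{\ln\ln n}{\ln\ln\ln n}\right).
\end{equation}

\subsection{Walks}

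Every constraint $g$ receives an \emph{alarm time} $\pi(g)$, chosen independently
and uniformly from $[N]$. Many walks will share the same alarm times, which play a
role similar to the table of random values in the analysis of Moser and Tardos
\cite{MT}.

A \emph{walk} can be started whenever $\emptyset$ is open, and it makes no
queries. It maintains an open set $S$, a set $X\subseteq H\setminus S$ of
\emph{waiting} constraints, and a vector of \emph{counters}
$\ph\in\mathbb{Z}^H$. Initially, $S=X=\emptyset$ and $\ph=0$. A constraint
$g\notin S$ \emph{wakes} at the first moment at which $\ph(g)\ge\pi(g)$, so it
wakes at most once. Step $t=1,\dots,T$ has three parts.
\begin{enumerate}
\item As long as one of the following moves leads to an open set, apply it to $S$
and delete the added constraints from $X$.
\begin{itemize}
\item[(a)] Add one constraint $x\in X$.
\item[(b)] Add a set $E\subseteq X$ with $r\le|E|\le\ell$, together with one
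constraint $g\notin S\cup E$. We call $g$ an \emph{extra}.
\end{itemize}
\item If $|S|\ge m-4n/K$, choose the void key. Otherwise choose a key as in
Lemma~\ref{lem:pool}. Let $P_t$ be its pool at $S$.
\item Increase $\ph(g)$ by one for all $g\in P_t$. The constraints that wake as a
result join $X$.
\end{enumerate}

Part 2 is possible without queries. As no move (a) applies, (\ref{eq:open}) gives
$X\cap F(S)=\emptyset$, so a suitable key exists. As no move (b) applies, all sets
at which Definition~\ref{def:pool} evaluates $W$ are solved, provided that
$A,D\subseteq X$. We can therefore try all such keys.

Between the steps, we occasionally round the counters. For $0\le j\le J$, cut
$[T]$ into consecutive intervals of length $Lq^j$, the \emph{blocks} of level $j$.
Blocks of level $0$ are called \emph{episodes}. A block $I$ of higher level
consists of $q$ \emph{children} $I_1,\dots,I_q$, in this order. After each step,
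we process the blocks that end with it, by increasing level. The \emph{gain}
$\psi(I)$ is the change of $\ph$ from the beginning of $I$ until $I$ has been
processed.
\begin{itemize}
\item To process an episode, declare all waiting constraints \emph{lost} and set
$X=\emptyset$.
\item To process a block $I$ of higher level, let
\[
\psi^*(I)=\sum_{i=1}^q\psi(I_i),\qquad \Delta(I)=q\,\psi(I_1)-\psi^*(I).
\]
Call $I$ \emph{steady} if $\|\Delta(I)\|_1\le n|I|/q^2$. If $I$ is steady and more
than $|I|/q$ of its steps lie in no block rounded so far, then $I$ is
\emph{rounded}: we add the \emph{correction} $\Delta(I)$ to $\ph$. Constraints that
wake because of a correction are \emph{lost}.
\end{itemize}
Thus $\psi(I)=q\,\psi(I_1)$ if $I$ is rounded, and $\psi(I)=\psi^*(I)$ otherwise.
By induction, all entries of $\psi(I)$ and $\psi^*(I)$ lie between $0$ and $|I|$.
A lost constraint never waits again, and can enter $S$ only as an extra.

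The final set $S$ is the \emph{end} of the walk. Statements about all walks refer
to all executions of these rules, for all sets of earlier queries.

\subsection{Most steps are predictable}

If $I$ is an inclusion-maximal rounded block, we call $I\setminus I_1$ a
\emph{leap}. The \emph{target} $\hat\ph$ of the leap is the value of $\ph$ at the
beginning of $I$, plus $q\,\psi(I_1)$. It is determined when the leap begins, and
it is the value of $\ph$ when the leap is over. Steps outside the leaps are
\emph{plain}.

An \emph{appearance} is a pair $(g,t)$ with $g\in P_t$. It is \emph{irregular} if
$t$ is plain, or if $t$ lies in a leap and raises $\ph(g)$ to a value above
$\hat\ph(g)$. The variance argument in the next proof is familiar from selective
prediction \cite{Dru,QV}.

\begin{Lemma}\label{lem:round}
In every walk,
\begin{itemize}
\item[(i)] the $1$-norms of the corrections sum to at most $nT/q$;
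\item[(ii)] at most $3T/q$ steps are plain;
\item[(iii)] at most $4nT/q$ appearances are irregular.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) A rounded block $I$ covers more than $|I|/q$ steps for the first time. So the
rounded blocks have total length at most $qT$, and each contributes at most
$n|I|/q^2$.

(ii) Let $e_j\in[0,nT]$ be the sum of $\|\psi(I)\|_2^2/|I|$ over all blocks of
level $j$. For a block $I$ of positive level,
\[
\sum_{i=1}^q\frac{\|\psi(I_i)\|_2^2}{|I_i|}-\frac{\|\psi^*(I)\|_2^2}{|I|}
=\frac{q}{|I|}\sum_{i=1}^q\Bigl\|\psi(I_i)-\frac{\psi^*(I)}{q}\Bigr\|_2^2
\ge\frac{\|\Delta(I)\|_1^2}{qn|I|}.
\]
This is at least $n|I|/q^5$ if $I$ is not steady. Rounding changes
$\|\psi^*(I)\|_2^2/|I|$ by at most $2\|\Delta(I)\|_1$. Summing over all blocks of
positive level and using (i), we get
\[
nT\ \ge\ e_0-e_J\ \ge\ \frac{n}{q^5}\sum_{I\text{ not steady}}|I|-\frac{2nT}{q}.
\]
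So the blocks that are not steady have total length at most $3q^5T$, and on one of
the $J=3q^6$ positive levels their total length is at most $T/q$. A steady block
$I$ has at most $|I|/q$ steps outside all rounded blocks. Hence at most $2T/q$
steps lie in no rounded block. The first children of the maximal rounded blocks
account for at most $T/q$ further plain steps.

(iii) The plain steps contribute at most $3nT/q$ appearances. In a leap, the
quantity $\max(0,\ph(g)-\hat\ph(g))$ starts and ends at $0$. It grows by one with
each irregular appearance of $g$, and it decreases only through corrections. By
(i), the leaps contribute at most $nT/q$ irregular appearances.
\end{proof}

\subsection{Few exceptions}

Let $M_t$ be the set of constraints, other than extras, that enter $S$ in step
$t$. Pools avoid $X$, and $X$ is empty during corrections, so the counter of a
waiting constraint does not change. Therefore
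\begin{equation}\label{eq:match}
\pi(g)=\ph(g)\text{ at the beginning of step }t,\qquad\text{for all }t
\text{ and }g\in M_t.
\end{equation}
Let $Q_t$ be the set of constraints with an irregular appearance before step $t$
in the episode of $t$. The members of $\bigcup_t(M_t\cap Q_t)$ are the
\emph{irregular constraints}. By Lemma~\ref{lem:round}(iii),
\begin{equation}\label{eq:Q}
\sum_t|Q_t|\le 4nTL/q\le nT/w.
\end{equation}

The \emph{frame} of a walk lists its rounded blocks, its $T$ keys, and its extras
together with their steps. There are at most $n/r$ extras, so the number of frames
is at most
\begin{equation}\label{eq:frames}
2^T\cdot\bigl((n+1)^{2\ell}+1\bigr)^T\cdot(nT+1)^{n/r}=\exp(O(n^{0.9})).
\end{equation}

Which sets are open will depend on $\pi$ in a way that we cannot control. We
therefore need a statement about all walks at once.

\begin{Lemma}\label{lem:few}
With probability $1-o(1)$ over $\pi$, every walk has at most $n/K$ irregular
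constraints and at most $n/K$ lost constraints.
\end{Lemma}

\begin{proof}
Fix a frame. A sequence $M=(M_1,\dots,M_T)$ is \emph{possible} if it occurs with
this frame in some walk, for some $\pi$. A pool depends only on $V$, on $S$ and on
the key. Hence the frame and $M_1,\dots,M_{t-1}$ determine, without reference to
$\pi$, the counters up to the beginning of step $t$ and the set $Q_t$. Write
$|M|=\sum_t|M_t|\le n$ and $i(M)=\sum_t|M_t\cap Q_t|$. We claim that
\begin{equation}\label{eq:kraft}
\sum_{M\text{ possible}}T^{-|M|}\,w^{i(M)}\le e^{2n}.
\end{equation}
To see this, generate $M_1,M_2,\dots$ at random. Put each $g\in H$ into $M_t$
independently with probability $u_{t,g}/(1+u_{t,g})$, where $u_{t,g}=w/T$ for
$g\in Q_t$ and $u_{t,g}=1/T$ otherwise. Stop if the sets so far do not begin a
possible sequence. A possible $M$ is generated with probability
\[
\frac{T^{-|M|}w^{i(M)}}{\prod_{t,g}(1+u_{t,g})}
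\ \ge\ T^{-|M|}w^{i(M)}\exp\Bigl(-n-\frac wT\sum_t|Q_t|\Bigr).
\]
These probabilities sum to at most $1$, so (\ref{eq:Q}) gives (\ref{eq:kraft}).

For a fixed possible $M$, the sets $M_t$ are disjoint, and the event
(\ref{eq:match}) has probability at most $N^{-|M|}\le K^nT^{-|M|}$. Since
$w^{n/K}=K^{2n}$, the probability that some walk with our frame has more than
$n/K$ irregular constraints is at most
\[
K^n\,e^{2n}\,w^{-n/K}=(e^2/K)^n.
\]

We turn to the lost constraints and again fix $M$. Let $\Lambda_g$ consist of the
values of $\ph(g)$ at the ends of the episodes, before any corrections, and of the
values that $\ph(g)$ passes or reaches in an upward correction. These sets are
determined by the frame and $M$. By Lemma~\ref{lem:round}(i),
\[
\sum_g|\Lambda_g|\le nT/L+nT/q\le nN/w.
\]
A lost constraint $g$ lies in no $M_t$ and has $\pi(g)\in\Lambda_g$. Let $Y$ count
the constraints with these two properties. Then $Y$ is independent of the event
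(\ref{eq:match}), and
\[
\E[w^Y]\le\prod_g\bigl(1+w|\Lambda_g|/N\bigr)\le e^n.
\]
So $Y>n/K$ has probability at most $e^nw^{-n/K}$. By (\ref{eq:kraft}), the
probability that some walk with our frame loses more than $n/K$ constraints is at
most $K^ne^{3n}w^{-n/K}=(e^3/K)^n$. As $K\to\infty$, a union bound over the frames
(\ref{eq:frames}) completes the proof.
\end{proof}

\begin{Lemma}\label{lem:long}
If a walk loses at most $n/K$ constraints, its end has size at least $m-4n/K$.
\end{Lemma}

\begin{proof}
Otherwise, Lemma~\ref{lem:pool} gives $|P_t|\ge4n/K-\ell>3n/K$ for all $t$, so
there are more than $3nT/K$ appearances. Pools avoid $S\cup X$, so a constraint
that is never lost does not appear again after waking. It thus appears at most $N$
times, plus the amount by which corrections decrease its counter. A lost
constraint appears at most $T$ times. By Lemma~\ref{lem:round}(i), the total is at
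most $nN+nT/q+nT/K\le3nT/K$, a contradiction.
\end{proof}

\subsection{Counting the ends}

\begin{Lemma}\label{lem:ends}
There is a number $\Gamma=\exp(O(n\ln K/K))$, depending only on $n$, such that
with probability at least $1/2$ over $\pi$, the walks have at most $\Gamma$
different ends, all of size at least $m-4n/K$.
\end{Lemma}

\begin{proof}
The leaps and the single plain steps partition $[T]$ into \emph{segments}, which
can be read off the frame. A \emph{code} consists of a frame, a set $Z$ of at most
$2n/K$ constraints that are not extras, and a label for each $g\in Z$. The label
is a segment or the word ``lost''. Constraints that are neither extras nor in $Z$
are \emph{ordinary}.

Given $V$ and $\pi$, we decode a code as follows. Start with $S=\emptyset$ and
$\ph=0$, and go through the segments $\Sigma$ in order. First add to $S$ the
extras of the steps in $\Sigma$ and the members of $Z$ with label $\Sigma$.
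\begin{itemize}
\item If $\Sigma$ is a plain step, increase the counters in the pool of its key at
$S$. Then apply the corrections of the rounded blocks that end here. Such a block
lies within the first child of a maximal rounded block, so it consists of plain
steps and its correction is known.
\item If $\Sigma$ is a leap, set $\ph$ to its target $\hat\ph$, and add to $S$ all
ordinary constraints $g$ with $\pi(g)\le\hat\ph(g)$.
\end{itemize}
The code is \emph{valid} if the keys used are disjoint from the current set $S$,
and if every $g\in Z$ labeled with a segment $\Sigma$ satisfies
\begin{equation}\label{eq:valid}
0\le\pi(g)-\ph(g)\le|\Sigma|\quad\text{at the beginning of }\Sigma.
\end{equation}

Decoding never looks at the alarm times in $Z$. So, given all other alarm times,
the conditions (\ref{eq:valid}) are independent, and each holds with probability
at most $2|\Sigma|/N$. These bounds sum to $2T/N=2K$ over all segments. The
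expected number of valid codes is therefore at most
\[
\exp(O(n^{0.9}))\binom{n}{\le2n/K}(1+2K)^{2n/K}=\exp(O(n\ln K/K)).
\]
Let $\Gamma$ be four times this bound, rounded up. With probability at least
$3/4-o(1)$, there are at most $\Gamma$ valid codes and the conclusion of
Lemma~\ref{lem:few} holds. Fix such a $\pi$. In view of Lemma~\ref{lem:long}, it
remains to show that the end of every walk is the result of a valid code.

Take the frame of the walk, and let $Z$ consist of its lost and its irregular
constraints, extras excepted. Label an irregular constraint with the segment in
which it enters $S$. We show by induction that decoding reproduces $S$ and $\ph$
after each segment. If $S$ is reproduced in a segment, then so is $\ph$. Extras
and members of $Z$ are treated correctly by construction, so let $g$ be ordinary.

If $g$ never wakes, it never enters $S$, and $\ph(g)<\pi(g)$ throughout. Hence
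decoding does not add it either. If $g$ wakes, it is not lost, so it enters $S$
later in the same episode. As $g$ is not irregular, it woke in a leap with
$\pi(g)\le\hat\ph(g)$. A leap is a union of episodes, so $g$ enters $S$ in this
leap, and decoding adds it there. Decoding does not add it earlier, since
$\ph(g)<\pi(g)$ at the end of all earlier leaps.

Finally, we check (\ref{eq:valid}). For a plain step, it follows from
(\ref{eq:match}). A constraint labeled with a leap wakes in this leap. The part of
the leap up to that moment consists of completed blocks and an initial part of an
episode, so the counter has grown by at most $|\Sigma|$.
\end{proof}

\begin{Theorem}\label{thm:core}
In a violator space $(H,V)$ with $n$ constraints, a basis of $H$ can be found in
expected time
\[
\exp\left(O\left(n\,\frac{(\ln\ln\ln n)^2}{\ln\ln n}\right)\right),
\]
where a violation test takes unit time.
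\end{Theorem}

\begin{proof}
Choose $\pi$, and repeat the following while $\emptyset$ is open. Perform a walk,
with end $S$. If $|S|<m-4n/K$, or if this was walk number $\Gamma+1$, give up.
Otherwise query all sets $C\supseteq S$ of size $\max(m,|S|)$. There are at most
$\binom{n}{\le4n/K}=\exp(O(n\ln K/K))$ of them.

The end of a walk is open before these queries, and it is solved afterwards by
Lemma~\ref{lem:W}(iii). So the ends are all different, and by Lemma~\ref{lem:ends}
we give up with probability at most $1/2$. In that case we start from scratch with
a new $\pi$.

One attempt makes $\exp(O(n\ln K/K))$ queries. A walk finds its moves and keys by
exhaustive search, with $n^{O(\ell)}$ scans of the list of queries. The bound now
follows from (\ref{eq:K}).
\end{proof}

\section{Upper bound for violator spaces}\label{sec:main}

We now reduce the general case to $n\le4\delta$. A \emph{subproblem} asks for a
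basis of some $G\subseteq H$. This is the same as finding a basis in the violator
space on $G$ with the map $G'\mapsto V(G')\cap G$, whose dimension is again at most
$\delta$. From a basis of $G$, we obtain $V(G)$ with at most $n$ tests.

Clarkson's algorithms \cite{C95} take us part of the way. As shown in
\cite[Section~4]{GMRS}, they find a basis in any violator space with an expected
number of
\begin{equation}\label{eq:clarkson}
\begin{gathered}
O(\delta n+\delta^3\sqrt n\log n)\text{ violation tests, and}\\
O(\delta^2\log n)\text{ subproblems of size at most }6\delta^2.
\end{gathered}
\end{equation}
To get below $\delta^2$, we combine the halving algorithm of learning theory
\cite{Lit} with the symmetry argument behind the sampling lemma \cite{GW}.

\begin{Lemma}\label{lem:halving}
For every integer $k\ge1$, a basis of $H$ can be found by solving an expected
number of $O(\delta\log n)\binom{n}{\le2\delta/k}$ subproblems of size at most
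$(k+2)\delta$, with $n$ further tests for each.
\end{Lemma}

\begin{proof}
A \emph{candidate} is a set of at most $\delta$ constraints that meets every set
$V(G)$ computed so far. In one round, draw candidates $B_1,\dots,B_k$
independently and uniformly, and let $R$ be their union. Compute $V(R\cup Y)$ for
all $Y\subseteq H$ with $|Y|\le2\delta/k$. If one of these sets is empty, we have
found a basis of $H$ and stop.

Until then, a basis $B^*$ of $H$ remains a candidate. Indeed, if
$B^*\cap V(G)=\emptyset$, locality gives $V(G)=V(G\cup B^*)=V(B^*)=\emptyset$.

For the analysis, fix a basis $B(U)$ of every set $U$. Draw one more independent
candidate $B_0$, and let $U=R\cup B_0$. The $k+1$ sets
$Y_i=B(U)\setminus\bigcup_{j\ne i}B_j$ are disjoint, so by symmetry
$\E|Y_0|\le\delta/(k+1)$. With probability at least $1/2$, the round therefore
computes $V(R\cup Y_0)$. By monotonicity, this set equals $V(U)$, which is disjoint
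from $B_0$. So each round at least halves the expected number of candidates, which
we count as zero after stopping. Initially there are at most $(n+1)^\delta$, so the
expected number of rounds is $O(\delta\log n)$.
\end{proof}

\begin{Lemma}\label{lem:bundle}
For $n>4\delta$, a basis of $H$ can be found by solving an expected number of
$\exp(O(\delta(\ln\ln\ln\delta)^2/\ln\ln\delta))$ subproblems of size at most
$n/2$, with $n$ further tests for each.
\end{Lemma}

\begin{proof}
Partition $H$ into $4\delta$ \emph{bundles} of size at most
$\lceil n/(4\delta)\rceil$. For a family $\mathcal G$ of bundles, let
$V'(\mathcal G)$ be the family of bundles that meet $V(\bigcup\mathcal G)$.
Consistency and locality carry over from $V$ to $V'$. By monotonicity, the bundles
that meet a basis of $\bigcup\mathcal G$ have the same image under $V'$ as
$\mathcal G$. So the bundles form a violator space of dimension at most $\delta$,
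and we apply Theorem~\ref{thm:core} to it. Each of its violation tests requires one
subproblem of size at most $n/4+\delta\le n/2$. One more such subproblem turns the
resulting bundles into a basis of $H$.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $(H,V)$ be a violator space with $n$ constraints and dimension at most
$\delta$. A basis of $H$ can be found with an expected number of
\[
O(\delta n)+\exp\left(O\left(\delta\,
\frac{(\ln\ln\ln\delta)^3}{\ln\ln\delta}\right)\right)
\]
violation tests.
\end{Theorem}

\begin{proof}
By (\ref{eq:clarkson}), we may assume that $\delta$ is large. Consider a problem of
size at most $6\delta^2$. Lemma~\ref{lem:halving} with $k=\lceil\ln^2\delta\rceil$
reduces it to $\exp(O(\delta/\ln\delta))$ subproblems of size
$O(\delta\ln^2\delta)$. The same lemma with $k=\lceil(\ln\ln\delta)^2\rceil$
reduces each of these to $\exp(O(\delta/\ln\ln\delta))$ subproblems of size
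$O(\delta(\ln\ln\delta)^2)$. After $O(\ln\ln\ln\delta)$ nested applications of
Lemma~\ref{lem:bundle}, the size is at most $4\delta$, and we use
Theorem~\ref{thm:core}.

Every subproblem is solved with fresh random choices, so the expectations
multiply. The total is
$f=\exp(O(\delta(\ln\ln\ln\delta)^3/\ln\ln\delta))$ tests. For general $n$,
(\ref{eq:clarkson}) now gives
$O(\delta n+\delta^3f\,n^{2/3})=O(\delta n+(\delta^3f)^3)$ tests.
\end{proof}

Drawing the candidates in Lemma~\ref{lem:halving} is the only part of this
algorithm for which we have no subexponential time bound.

\section{Unique Sink Orientations}\label{sec:uso}

We conclude with the best-known source of cyclic violator spaces. A \emph{unique
sink orientation} directs the edges of the $d$-cube so that every face has exactly
one sink. A \emph{vertex evaluation} reveals the directions of the edges at one
vertex, and the task is to find the sink of the whole cube \cite{SzW}. For acyclic
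orientations, $\exp(O(\sqrt d))$ evaluations suffice \cite{G02,HZ}, and
$d^{\Omega(\log d)}$ are necessary \cite{BDM}.

A general orientation yields a violator space with $2d$ constraints \cite{GMRS}, so
Theorem~\ref{thm:core} applies. We can do much better, because a known part of the
solution can now be fixed, and this reduces the dimension. A single random sample
then replaces the counters of Section~\ref{sec:core}.

We view vertices as subsets of $[d]$. For disjoint $S,Q\subseteq[d]$, the face
$(S,Q)$ consists of the vertices that avoid $S$ and contain $Q$. Its codimension is
$|S|+|Q|$. Let $z(S)$ be the sink of $(S,\emptyset)$. It is also the sink of every
subface that contains it. Our algorithm calls itself on faces. The set $S$ is
\emph{solved} if one of these calls has returned $z(S)$, which we can recognize by
evaluating the returned vertices, and it is \emph{open} otherwise. Since
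$g\notin z(S)$ implies $z(S+g)=z(S)$, we have
\begin{equation}\label{eq:bit}
S\text{ open},\ S+g\text{ solved}\quad\Longrightarrow\quad g\in z(S).
\end{equation}

\subsection{From the sample to all coordinates}

Let $d$ be large, and set
\[
\lambda=\lceil\ln d\rceil,\quad\gamma=d^{-1/3},\quad s=\lceil\gamma d\rceil,\quad
k_0=\lambda^4/\gamma,\quad t_k=\lfloor k/(400\gamma)\rfloor.
\]
Let $R\subseteq[d]$ be a uniformly random set of size $s$. A \emph{position} is a
set $S=(R\setminus X)\cup Y$, where $X\subseteq R$, $Y\subseteq[d]\setminus R$ and
$|Y|\le2\lambda/\gamma$. We write $k=|X|$. For $g\notin S$, let
\[
O_S(g)=[d]\setminus\bigl(z(S+g)\cup S\cup\{g\}\bigr)
\]
be the set of coordinates that $z(S+g)$ omits without being forced to.

A \emph{hint} for $S$ consists of a set $D$ of at most $2\lambda^2/\gamma$
coordinates and a sequence $D'$ of $\lceil\lambda^2/\gamma\rceil$ coordinates, all
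outside $S$. Together with $S$ and $k$, it defines
\begin{align*}
\Phi_0&=\{i\notin S:\ i\in O_S(x)\text{ for at most an $8\lambda\gamma$-fraction
of the entries $x$ of }D'\},\\
\Phi_1&=\{g\notin S:\ |O_S(g)\cap D|\ge2\lambda^2\},\\
\Phi_2&=\{g\notin S:\ |U\setminus z(S+g)|\le\lambda^2k\}.
\end{align*}
Here $U$ consists of the $t_k$ smallest elements of $\Phi_0$. If $|\Phi_0|<t_k$, we
set $\Phi_2=\emptyset$. The vote among neighbors in $\Phi_0$ resembles the local
decoding of functions of low sensitivity \cite{GNSTW}.

\begin{Lemma}\label{lem:sample}
With probability $1-o(1)$ over $R$, the following holds for every position with
$k>k_0$, every hint, and $\Phi\in\{\Phi_0,\ \Phi_1\cup\Phi_2\}$:
\[
|X\setminus\Phi|\le k/\lambda\quad\Longrightarrow\quad|\Phi|\ge t_k.
\]
\end{Lemma}

\begin{proof}
Draw $R$ as a sequence. Fix $k$ and the places of $X$ in this sequence, in one of
at most $(es/k)^k$ ways, and condition on $R\setminus X$. There are
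$\exp(O(\lambda^3/\gamma))\le e^k$ choices for $Y$, the hint and the type of
$\Phi$. Each choice determines $\Phi$, while $X$ is still a random $k$-subset of
the remaining coordinates. If $|\Phi|<t_k$, the probability of
$|X\setminus\Phi|\le k/\lambda$ is at most
\[
2^k(2t_k/d)^{k-k/\lambda}\le(4e\,t_k/d)^k.
\]
Using $s\le2\gamma d$, the failure probability for this $k$ is at most
$(4e^3st_k/(kd))^k\le2^{-k}$. We sum over $k>k_0$.
\end{proof}

\subsection{Finding the sink}

The algorithm draws $R$ and applies the following rules to all positions $S$, until
they produce no new recursive call.
\begin{enumerate}
\item If $k\le k_0$, find the sink of $(S,\emptyset)$.
\item If $k>k_0$, consider every hint such that $S+x$ is solved for all entries $x$
of $D'$, and compute $\Phi_0$. If $|\Phi_0|\ge t_k$, find the sink of $(S+g,Q)$ for
all $g\notin S$ and all $Q\subseteq U\setminus\{g\}$ with
$|U\setminus Q|\le\lambda^2k$.
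\item If $k>k_0$, $S$ is open, and $S+g$ is solved for at least $t_k$ coordinates
$g\notin S$, let $Q$ consist of $t_k$ of them and find the sink of $(S,Q)$. By
(\ref{eq:bit}), this solves $S$.
\end{enumerate}

\begin{Lemma}\label{lem:closure}
If $R$ has the property in Lemma~\ref{lem:sample}, then $\emptyset$ is solved in
the end.
\end{Lemma}

\begin{proof}
Suppose not. Start with $S=\emptyset$, and let $X=R\setminus S$ throughout. As long
as one of the following moves leads to an open set, apply it: add one $x\in X$; or
add a nonempty $E\subseteq X$ with $|E|\ge\gamma|X|$, together with one more
coordinate. Moves of the second kind shrink $X$ by a factor $1-\gamma$, so there
are at most $2\lambda/\gamma$ of them. We thus arrive at an open position $S$. By
Rule~1, $k>k_0$.

As no move applies, $S+x$ is solved for all $x\in X$. Moreover,
\begin{equation}\label{eq:heavy}
|O_S(g)\cap X|\ge\gamma k\quad\Longrightarrow\quad S+g\text{ is solved},
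\end{equation}
because for $E=O_S(g)\cap X$, the set $S\cup E+g$ is solved and has the same sink
as $S+g$. Let
\[
X'=\{x\in X:\ |O_S(x)\cap X|<4\gamma k\}.
\]
We construct a hint for which $\Phi_1\cup\Phi_2$ contains all but $k/\lambda$
members of $X$.

Put each member of $X$ into $D$ with probability $\lambda^2/(\gamma k)$. By
Chernoff's inequality, some outcome has $|D|\le2\lambda^2/\gamma$ and satisfies,
for all $g\notin S$,
\[
|O_S(g)\cap X|\ge4\gamma k\ \Longrightarrow\ g\in\Phi_1\ \Longrightarrow\
|O_S(g)\cap X|\ge\gamma k.
\]
In particular, $X\setminus X'\subseteq\Phi_1$. If $X'=\emptyset$, any $D'$ with
entries in $X$ will do.

Otherwise, for $i\notin S$, let $f(i)$ be the fraction of the $x\in X'$ with
$i\in O_S(x)$. Draw the entries of $D'$ independently from $X'$. Again by
Chernoff's inequality, some outcome satisfies, for all $i\notin S$,
\[
f(i)\le4\lambda\gamma\ \Longrightarrow\ i\in\Phi_0\ \Longrightarrow\
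f(i)\le16\lambda\gamma.
\]
By the definition of $X'$, the average of $f$ over $X$ is less than $4\gamma$. So
$|X\setminus\Phi_0|\le k/\lambda$, and Lemma~\ref{lem:sample} gives
$|\Phi_0|\ge t_k$. The average of $|U\cap O_S(x)|$ over $x\in X'$ is at most
$16\lambda\gamma t_k\le\lambda k/25$, and
$|U\setminus z(S+x)|\le|U\cap O_S(x)|+1$. By Markov's inequality, all but
$k/\lambda$ members of $X'$ lie in $\Phi_2$, as desired.

Lemma~\ref{lem:sample} now gives $|\Phi_1\cup\Phi_2|\ge t_k$. For $g\in\Phi_1$, the
set $S+g$ is solved by (\ref{eq:heavy}). For $g\in\Phi_2$, it is solved by Rule~2
with $Q=U\cap z(S+g)$; the rule applies since the entries of $D'$ lie in $X$. But
then Rule~3 solves $S$, a contradiction.
\end{proof}

\begin{Theorem}\label{thm:uso}
The sink of a unique sink orientation of the $d$-cube can be found in expected time
$\exp(O(d^{2/3}\log^5d))$, where a vertex evaluation takes unit time.
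\end{Theorem}

\begin{proof}
We use brute force for small $d$. For large $d$, we repeat the algorithm with new
samples until $\emptyset$ is solved. By Lemmas~\ref{lem:sample}
and~\ref{lem:closure}, the expected number of attempts is at most $2$.

In one attempt, Rule~1 makes $\exp(O(\lambda^5/\gamma))$ calls, on faces of
codimension at least $s-k_0\ge\gamma d/2$. For each $k>k_0$, Rules~2 and~3 make
$\exp(O(\lambda^3k))$ calls, on faces of codimension at least
$t_k-\lambda^2k\ge k/(1000\gamma)$. So the calls fall into at most $d$ groups. Each
group consists, for some $c\ge d^{2/3}/2$, of $\exp(O(\lambda^5\gamma c))$ faces of
codimension at least $c$. Since $k\le s$, the work outside the recursive calls is
$\exp(O(\lambda^3d^{2/3}))$.

The function $\Psi(d)=d^{2/3}\ln^5(d+2)$ satisfies
$\Psi(d)-\Psi(d-c)\ge\frac23\gamma c\ln^5d$. Suppose that the expected time is at
most $C\exp(C\Psi(d'))$ in all dimensions $d'<d$. If the constant $C$ is large
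enough, each group then costs at most $C\exp(C\Psi(d))/(4d)$, and the remaining
work costs at most $C\exp(C\Psi(d))/4$. The bound follows by induction.
\end{proof}

A linear complementarity problem with a $d\times d$ P-matrix induces a unique sink
orientation whose vertices can be evaluated with polynomially many arithmetic
operations \cite{StW,SzW}. Hence it can be solved with an expected number of
$\exp(O(d^{2/3}\log^5d))$ arithmetic operations, whatever the size of its entries.

For general violator spaces, our saving in the exponent is much smaller, mainly
because Lemma~\ref{lem:round} has only logarithmically many time scales to choose
from. We do not know whether $O(\delta n)+\exp(\delta^{1-\varepsilon})$ violation
tests suffice for some $\varepsilon>0$.

\end{document}
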